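# Smooth Fano fourfolds have anticanonical degree at most 800

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth complex Fano fourfold, of any Picard number, satisfies $(-K_X)^4\le 800$. Exactly two have larger degree than $\mathbb P^4$.

## 1. Introduction

**Theorem.** *Let $X$ be a smooth complex Fano fourfold with $(-K_X)^4\ge 625$. Then $X$ is isomorphic to*
$$\mathbb P_{\mathbb P^3}(\mathcal O\oplus\mathcal O(3)),\qquad \mathbb P_{\mathbb P^3}(\mathcal O\oplus\mathcal O(2)),\qquad\text{or}\qquad \mathbb P^4,$$
*of degrees $800$, $640$ and $625$ respectively.*

The resulting bound $624$ for all other Fano fourfolds is also sharp. It is attained by $\mathbb P_Q(\mathcal O\oplus\mathcal O(2))$, where $Q$ is the quadric threefold.

**Previous results.** Kollár, Miyaoka and Mori [KMM] bounded the degree of Fano manifolds in every dimension, but their bound is enormous already in dimension four. Sharp bounds were known under additional hypotheses.

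- Hwang [Hw] proved the bound $625$ for Picard number one.
- The bound $625$ holds for K-semistable fourfolds (Fujita [Fu]) and for those with semistable tangent bundle (Lyu–Zhang [LZ]).
- The bound $800$ holds in the toric case, by the classification of Batyrev and Sato [Ba, Sa].
- For $\mathbb Q$-factorial Gorenstein Fano fourfolds of Picard number one, Bie and Yu [BY] obtained the sharp bounds $648$ (terminal case) and $3528$ (canonical case).

To my knowledge, the sharp bound for all smooth Fano fourfolds was open, as was the classification above.

**Method.** The framework is the one Casagrande [C13] introduced to bound Picard numbers. She studies rational contractions of fiber type, using the fact that anticanonical degrees of curves increase under $K$-negative birational steps. We first use the jet filtration of [LZ], weighted by Harder–Narasimhan slopes as in [BY], and optimize it over curve classes. This shows that large degree forces a rational contraction that contracts every standard rational curve. We then treat bases of dimension one, two and three, using Casagrande's degree inequality and the combs of [KMM]. We use the classification of Fano threefolds, but no classification of fourfolds.

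## 2. Tools

Throughout, $X$ is a smooth Fano fourfold and $L=-K_X$. The degree of a curve is its anticanonical degree, and $x_+=\max(x,0)$. We use the following known results.

**(A)** [C13, §2 and Remarks 3.6, 3.7]. Let $H$ be a movable divisor on $X$. There are a smooth projective $\widetilde X$, isomorphic to $X$ in codimension one, and a contraction $\pi\colon\widetilde X\to Z$ such that $-K_{\widetilde X}$ is $\pi$-ample and $H$ is the pullback of an ample $\mathbb Q$-divisor. We call $\pi$ a *rational contraction* of $X$.

One obtains $\widetilde X$ by a blow-up $g$ of disjoint planes, possibly none, followed by a blow-down $h$ of the exceptional divisors $E_i$ to disjoint *exceptional lines* $\ell_i\cong\mathbb P^1$. These have normal bundle $\mathcal O(-1)^3$, and $h^*(-K_{\widetilde X})=g^*L+\sum E_i$. Hence every irreducible curve $\Gamma\ne\ell_i$ through a point $x\in\ell_i$ satisfies
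$$-K_{\widetilde X}\cdot\Gamma\ge 1+\operatorname{mult}_x\Gamma. \tag{1}$$

**(B)** [C12, Proposition 2.4]. For a prime divisor $W$ on a Fano manifold, there is a minimal model program, ending in a Mori fiber space, all of whose rays are $K$-negative and positive on the transform of $W$.

**(C)** (Ando, Wiśniewski; see [AW, Theorem 4.1].) An elementary $K$-negative contraction of a projective manifold with fibers of dimension at most one has smooth target. It is a conic bundle or the blow-up of a smooth center of codimension two.

**(D)** A curve class $\alpha$ on a projective manifold $Y$ is *movable* if it is nonnegative on effective divisors. Put $\deg_\alpha\mathcal F=c_1(\mathcal F)\cdot\alpha$. Harder–Narasimhan (HN) filtrations exist for this degree, and reflexive tensor products of semistable sheaves are semistable [GKP]. An HN term of $T_Y$ with positive minimal slope is an algebraically integrable foliation [CP].

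We often bound a volume by filtering sections by their order of vanishing along a subvariety. For an ample $M$ on an $n$-fold $Y$ and a prime divisor $W$, this gives [LM, §4]
$$M^n=n\int_0^\tau\operatorname{vol}_{Y|W}(M-sW)\,ds,$$
where $\tau$ is the pseudoeffective threshold and $\operatorname{vol}_{Y|W}$ is the restricted volume.

### Free curves

We refer to [K96, II.3 and IV.2]. A *free family* on a projective $n$-fold $Y$ is a component of $\operatorname{Hom}(\mathbb P^1,Y)$ whose general member $C$ is nonconstant with $T_Y|_C$ globally generated. We use the same letter for the family and its general member. The general member avoids any given subset of codimension two. Non-free rational curves of bounded degree lie in a proper closed subset.

Let $r(C)$ be the number of positive summands of $T_Y|_C$. The pairs of points joined by members of the family form an irreducible set of dimension $n+r(C)$. We have $-K_Y\cdot C\ge r(C)+1$, with equality exactly when $C$ is *standard*:
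$$T_Y|_C=\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^{n-1-p}.$$
A Fano manifold has a finite, nonzero number of standard families.

Suppose $C$ is not tangent to a saturated subsheaf $\mathcal F\subset T_Y$. Then $(T_Y/\mathcal F)|_C$ is globally generated and contains $\mathcal O(2)$, while $\mathcal F|_C$ injects into the normal sheaf of $C$. Hence
$$\deg_C\mathcal F\le -K_Y\cdot C-2,\qquad \deg_C\mathcal F\le\min(\operatorname{rk}\mathcal F,p)\ \text{ if $C$ is standard}. \tag{2}$$

A collection of free families is *generating* if no nonconstant rational function is constant on the general member of each. Such families cannot all be tangent to a proper algebraically integrable foliation.

If $\alpha$ is a positive combination of a finite generating collection, then **all HN slopes of $T_Y$ are positive**. Indeed, they are nonnegative by freeness. If the last slope were zero, all the families would be tangent to the preceding HN term by (2), contradicting (D).

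**Lemma 2.1.** *A nonempty, non-generating collection of free families on $X$ is contracted by a rational contraction with $1\le\dim Z\le3$.*

*Proof.* The rational function defines a pencil without fixed components, of class $H\neq0$. General members of the families avoid its base locus, so they have $H$-degree zero. Apply (A). ∎

**Lemma 2.2.** *Let $W$ be a prime divisor on a projective manifold $Y$ with $\rho(Y)>1$. Suppose all curves in $W$ are numerically proportional in $Y$. Then the contraction of a $K$-negative extremal ray $R$ with $W\cdot R>0$ is finite on $W$ and is as in* (C).

*Proof.* If a curve of $W$ were contracted, then $W$ would map to a point. This would give $W\cdot R<0$ in the birational case and $W\cdot R=0$ in the fiber type case. So each nontrivial fiber meets $W$ in a finite set. Since $W$ is ample on that fiber, the fiber is a curve. ∎

## 3. Jets and standard curves

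**Lemma 3.1.** *Let $Y$ be a projective $n$-fold and $\alpha$ a movable class for which $T_Y$ has HN slopes $\mu_1\ge\dots\ge\mu_n>0$, listed with multiplicity. Let $M$ be a big $\mathbb Q$-divisor. For $t>M\cdot\alpha$ and $R=\mathbb R^n_{\ge0}$,*
$$\operatorname{vol}(M)\le\frac{n!}{t-M\cdot\alpha}\int_R\Big(t-\sum\mu_ix_i\Big)_+dx. \tag{3}$$
*In particular,*
$$\operatorname{vol}(M)\le\Big(\frac{n+1}{n}\Big)^n\frac{(M\cdot\alpha)^n}{\mu_1\cdots\mu_n}. \tag{4}$$
*Let $e_1,\dots,e_n$ be a basis adapted to the HN filtration at a very general point $y$. Suppose a general vector of $\langle e_i:i\in I\rangle$ is tangent at $y$ to a member of a free family $C$. Then* (3) *also holds with*
$$R=\Big\{x\in\mathbb R^n_{\ge0}:\sum_{i\in I}x_i\le M\cdot C\Big\}.$$

*Proof.* Take $m$ sufficiently divisible. Let $\mathcal K_j\subset H^0(mM)\otimes\mathcal O_Y$ be the kernel of evaluation on jets of order less than $j$. Then
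$$\mathcal Q_j=\mathcal K_j/\mathcal K_{j+1}\subset S^j\Omega_Y\otimes\mathcal O(mM),\qquad \sum_j\deg_\alpha\mathcal Q_j=0.$$
The fiber $U_j$ of $\mathcal Q_j$ at $y$ is the space of degree $j$ leading forms of sections. Fix a monomial order in the coordinates dual to the $e_i$. Let $\Sigma_j$ be the set of initial exponents of $U_j$, and put $r_j=|\Sigma_j|=\dim U_j$. The union $\Sigma$ of these sets has $h^0(mM)$ elements.

By (D), the HN filtration of $\bigwedge^{r_j}(S^j\Omega_Y\otimes\mathcal O(mM))$ is induced by that of $T_Y$. A wedge of monomials with exponents $\gamma$ has slope $\sum(mM\cdot\alpha-\mu\cdot\gamma)$. A rank one subsheaf of degree $\delta$ lies in the part with slopes at least $\delta$. Since $\det U_j$ has a nonzero coordinate on the wedge of its initial monomials,
$$\deg_\alpha\mathcal Q_j\le\sum_{\gamma\in\Sigma_j}(mM\cdot\alpha-\mu\cdot\gamma).$$
Summing over $j$ gives
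$$m(t-M\cdot\alpha)\,h^0(mM)\le\sum_{\gamma\in\Sigma}(mt-\mu\cdot\gamma)_+.$$
Letting $m\to\infty$ proves (3), provided $\Sigma\subset mR$. Taking $t=\frac{n+1}{n}M\cdot\alpha$ gives (4).

It remains to check $\Sigma\subset mR$ for the smaller region. The space $\bigoplus U_j$ is closed under partial derivatives: extend a section to a local section of $\mathcal K_j$, and differentiate with respect to $y$.

Put $e=mM\cdot C$, and let $v$ be tangent to $C$ at $y$. Suppose $\partial_v^{e+1}P\ne0$ for some $P\in U_j$. Differentiating $P$ then gives a form in $U_{e+1}$ that is nonzero at $v$. The corresponding section has a zero of order exactly $e+1$ on $C$, which is impossible in degree $e$. Thus $\partial_v^{e+1}P=0$ for all $v\in\langle e_i:i\in I\rangle$. So $P$ has degree at most $e$ in these variables. ∎

**Corollary 3.2.** *Let $C$ be a generating standard family on a smooth projective threefold, with $p\in\{1,2\}$. Then every $\mathbb Q$-divisor $M$ satisfies*
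$$\operatorname{vol}(M)\le\Big(\frac4{p+2}\Big)^3(M\cdot C)_+^3.$$

*Proof.* Take $\alpha=[C]$. The slopes are positive, so $C$ is tangent to no proper HN term. By (2), such a term would have slope at most $1\le(p+2)/3$. Hence the tangent bundle is semistable, and (4) applies. ∎

**Proposition 3.3.** *Let $\mathcal B$ be a finite set of nonzero movable classes on $X$ containing the classes of a generating collection. There is a movable $\alpha$, with $L\cdot\alpha=1$ and positive HN slopes $\mu_i$, with the following property.*

*Put $b_i=1/(4\mu_i)$, and let $\mathcal F_i$ be the HN term of rank $i$ whenever $b_i<b_{i+1}$. Then for every $\beta\in\mathcal B$,*
$$b_4\,L\cdot\beta-\sum_{i=1}^3(b_{i+1}-b_i)\deg_\beta\mathcal F_i\le L\cdot\beta. \tag{5}$$

*Proof.* Normalize the classes of $\mathcal B$ to have $L$-degree one. On their convex hull, each ordinate of the HN polygon is a finite-valued supremum of linear functions. It is therefore continuous, since the domain is a polytope. Choose $\alpha$ maximizing $\prod(\mu_i)_+$. The maximum is positive because $\mathcal B$ contains a generating collection.

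Put $\alpha_\varepsilon=(1-\varepsilon)\alpha+\varepsilon\beta$. An HN quotient $\mathcal Q$ of slope $\mu_{\mathcal Q}$ for $\alpha$ has all its $\alpha_\varepsilon$-slopes equal to $\mu_{\mathcal Q}+O(\varepsilon)$. This follows from subadditivity of $\mu_{\max}$ and superadditivity of $\mu_{\min}$. So for small $\varepsilon>0$ the new HN filtration refines the old one, and $\sum\log\mu_i$ changes by
$$\varepsilon\Big(\sum_{\mathcal Q}\frac{\deg_\beta\mathcal Q}{\mu_{\mathcal Q}}-4\Big)+O(\varepsilon^2).$$
The coefficient of $\varepsilon$ is nonpositive. Summation by parts gives (5). ∎

Note that $b_1\le\dots\le b_4$ and $\sum1/b_i=4$, so $b_4\ge1$. Let $\mathcal G$ be the largest proper HN term, possibly zero.

**Lemma 3.4.** *In this setting, suppose $X\not\cong\mathbb P^4$. Then $L^4<625$ under any of the following conditions:*

1. *$b_1b_2b_3b_4\le1$;*
2. *$b_2+2b_4\le3$;*
3. *$\mathcal B$ contains the class of a standard family $C$ not tangent to $\mathcal G$.*

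*Proof.* *Condition 1.* The AM–GM inequality forces $\mu_i=1/4$ for all $i$, so every basis is adapted. Since $X\not\cong\mathbb P^4$, it has a free family of degree at most $4$ by [CMS]. Apply (3) with $t=5/4$ and $R=\{x_4\le4\}$. The whole orthant would give $625$, and this smaller region gives strictly less.

*Condition 2.* We have $\sum b_i\le2b_2+2b_4\le6-2b_4\le4$, so condition 1 holds.

*Condition 3.* By (2) and (5),
$$b_1+\dots+b_p+2b_4\le p+2.$$
For $p=0,2,3$ this implies $\sum b_i\le4$. For $p=1$, inequality (5) gives condition 2 unless $\mathcal F_1$ exists and $\deg_C\mathcal F_1=1$. Assume we are in that case.

The positive part of $T_X|_C$ is then $T_{\mathbb P^1}\oplus\mathcal F_1|_C$. As $C$ moves through $y$, its tangent direction traces a curve in the projectivized tangent space. The tangent lines of this curve are the projectivized positive parts. They all pass through $[\mathcal F_{1,y}]$, so the curve is a line. We can therefore choose $e_1\in\mathcal F_1$ and $e_4$ tangent to $C$, and use $R=\{x_1+x_4\le3\}$.

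Put $u=\mu_1$ and $v=\mu_4$. Then $u+3v\le1$ and $1/u+2/v\le12$. By convexity, the tangent lines to the latter boundary at $(\frac14,\frac14)$ and $(\frac13,\frac29)$ give $u+2v\ge\frac34$ and $6u+27v\ge8$. So $(u,v)$ lies in the triangle with vertices
$$(\tfrac14,\tfrac14),\qquad(\tfrac13,\tfrac29),\qquad(\tfrac{17}{60},\tfrac7{30}).$$
Taking $t=13/10$ in (3), we obtain
$$L^4\le80\int_R\big(t-ux_1-v(x_2+x_3+x_4)\big)_+dx=\frac6{v^2}\,h_3(t,\,t-3u,\,t-3v).$$
Here $h_3$ is the sum of the ten cubic monomials in three variables. The integral is convex in $(u,v)$. At the three vertices the bound is less than $567$, $622$ and $623$ respectively. ∎

**Corollary 3.5.** *If $L^4\ge625$ and $X\not\cong\mathbb P^4$, then a rational contraction with $1\le\dim Z\le3$ contracts all standard families.*

*Proof.* Otherwise the standard families are generating, by Lemma 2.1. Take their classes as $\mathcal B$. One of them is not tangent to $\mathcal G$, contradicting Lemma 3.4. ∎

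## 4. Rational contractions onto a curve

In this section $F$ is a smooth Fano threefold and $V=(-K_F)^3$. The number $V$ is even, and $V\le62$ unless $F=\mathbb P^3$ [IP, Chapter 12].

**Lemma 4.1.** *For every prime divisor $W\subset F$,*
$$I:=V+\int_0^\infty\operatorname{vol}(-K_F-sW)\,ds\le155.$$

*Proof.* Let $\tau(W)$ be the pseudoeffective threshold. By [BJ, Proposition 3.11], $I\le V(1+\frac34\tau(W))$. For $\mathbb P^3$, direct integration gives $I\le128$. So we may assume $V\le62$ and $\tau(W)>2$.

*Case 1: $F$ contains no plane with normal bundle $\mathcal O(-2)$.*

Run the program (B) for an arbitrary prime divisor. By [Cu], a birational $K$-negative extremal contraction of a factorial terminal threefold is divisorial. Its target is again factorial, unless it contracts a plane with normal bundle $\mathcal O(-2)$.

This exception cannot occur. At its first occurrence, a curve meeting the image of the earlier exceptional divisors, and not contained in that image, would have degree at least two. Lines in the plane have degree one. So the plane would miss that image and lift to $F$.

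We thus obtain a birational morphism $F\to F'$ and a factorial Mori fiber space $F'\to B$.

- If $\dim B=2$, the conics show that the threshold is at most $2$.
- If $\dim B=1$, the threshold is at most $3$. It exceeds $2$ only if the general fiber is $\mathbb P^2$, since other del Pezzo surfaces have moving conics.
- If $B$ is a point, the threshold is at most the index of $F'$, hence at most $4$. If it exceeds $2$, then $F'$ is $\mathbb P^3$ or a quadric [IP, Theorem 3.1.14].

In particular, every prime divisor on $F$ has threshold at most $4$.

Now run the program for $W$. If $B$ is a point, pushing sections forward to $F'$ gives $I\le128$. Otherwise $F'\to B$ has general fiber $\mathbb P^2$. Filter sections along a general fiber of $F\to B$, whose threshold is at most $4$. This gives $\operatorname{vol}(-K_F-sW)\le12(3-s)_+^2$, so
$$I\le62+\int_0^3\min\{62,12(3-s)^2\}\,ds=248-\tfrac{124}3\sqrt{31/6}<155.$$

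*Case 2: $F$ contains a plane $D$ with normal bundle $\mathcal O(-2)$.*

Run (B) for $D$. By Lemma 2.2, the first step is a conic bundle, or the blow-up $F\to F_1$ of a smooth curve $\Gamma$ contained in the image $D_1$ of $D$. In the latter case write $E$ for the exceptional divisor and $e$ for its fiber.

If $\rho(F_1)>1$, Lemma 2.2 applies to the second step. That step cannot be a blow-up. Its exceptional divisor would be positive on all curves of $D_1$, so a fiber of degree one, different from $\Gamma$, would meet $\Gamma$. The transform of this fiber in $F$ would have nonpositive degree. So the second step is a conic bundle.

*Suppose the program ends in a conic bundle,* with general fiber $f$. Then $D\cdot f>0$, so $\tau(D)\le2$. Also $W\cdot f=0$, since $\tau(W)>2$. The base has Picard number one. Hence $N_1(F)$ is spanned by $f$, a line $l\subset D$, and $e$ if there was a blow-up.

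*Suppose instead that $\rho(F_1)=1$.* Then $l$ and $e$ span $N_1(F)$. If $\tau(D)>2$, then $D_1$ is a hyperplane section of $\mathbb P^3$ or $Q$. Its normalization is $\mathbb P^2$, so $F_1=\mathbb P^3$. The normal bundle of $D$ shows that $\Gamma$ is a plane cubic, and $V=40$. If $W\ne E$, then $I\le128$. If $W=E$, lines meeting $\Gamma$ give $\tau(W)\le3$, so $I\le130$.

In all remaining situations $\tau(D)\le2$, so $W\ne D$. The descriptions of $N_1(F)$ show that either $W\cdot l>0$, or $W\cdot l=0$ and $W\cdot e>0$. Filter sections along $D\cong\mathbb P^2$.

If $W\cdot l>0$, then $-K_F-sW-uD$ has degree at most $1+2u-s$ on $D$. If $W\cdot l=0$ and $W\cdot e>0$, its sections vanish along $E$ to normalized order at least $(s+u-1)_+$. After removing this fixed part, the degree on $D$ is at most $2+u-s$. Integrating in $s$ and $u$ gives
$$I\le62+\max\Big\{\int_0^2(1+2u)^3du,\ \int_0^2(2+u)^3du\Big\}=140.\qquad∎$$

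**Lemma 4.2.** *Suppose $x\in F$ satisfies $-K_F\cdot\Gamma\ge1+\operatorname{mult}_x\Gamma$ for every irreducible curve $\Gamma$ through $x$. Let $E$ be the exceptional divisor of the blow-up of $x$. Then, omitting pullbacks,*
$$J:=\int_1^\infty\operatorname{vol}(-K_F-uE)\,du<145.$$

*Proof.* Suppose $A=-K_F-\varepsilon E$ is nef and big. The volume equals $V-u^3$ for $u\le\varepsilon$. The Khovanskii–Teissier inequality $\operatorname{vol}(M)(A^3)^2\le(M\cdot A^2)^3$, valid for big $M$, gives
$$\int_\varepsilon^\infty\operatorname{vol}(-K_F-uE)\,du\le\frac{(V-\varepsilon^3)^2}{4\varepsilon^2}. \tag{6}$$
The hypothesis allows $\varepsilon=1$, which settles $V\le24$.

If $V\ge26$, then $-K_F$ embeds $F$ as an intersection of quadrics. Indeed, by Iskovskikh's classification the smooth exceptions have $V\le18$; see [PCS, §1, especially Remark 1.9]. No line passes through $x$, so the embedded tangent space at $x$ meets $F$ only at $x$. Thus $|-K_F-2E|$ has base locus inside $E$, where it is ample. We may therefore take $\varepsilon=2$. For $V\le48$ this gives
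$$J\le V-\tfrac{15}4+\tfrac1{16}(V-8)^2\le144.25.$$

For $V\ge50$, put $\Theta=\int_0^\infty\operatorname{vol}(-K_F-uE)\,du=J+V-\frac14$. It suffices to show $\Theta\le194$. By [IP, Chapter 12], $F$ is $Q$, one of the varieties in the table below, or a blow-up of $\mathbb P^3$ or $\operatorname{Bl}_{pt}\mathbb P^3$ along a curve.

For $Q$, formula (6) with $\varepsilon=3$ gives $\Theta\le162$. Blowing down a divisor that misses $x$ does not decrease $\Theta$. The point $x$ misses every divisor covered by curves of degree one. These include exceptional divisors over curves, and the negative sections in the last two rows below.

We are reduced to the cases in the table. In each, an automorphism moves $x$ to a torus-fixed point, and $\Theta=6\int_P(a+b+c)$ for the indicated polytope $P\subset\mathbb R^3_{\ge0}$.

| $F$ | $P$ | $\Theta$ |
|---|---|---|
| $\mathbb P^3$ | $a+b+c\le4$ | 192 |
| $\mathbb P^1\times\mathbb P^2$ | $a\le2,\ b+c\le3$ | 162 |
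| $\operatorname{Bl}_{pt}\mathbb P^3$, $x$ on the exceptional plane | $a\le2,\ b+c\le2+a$ | 188 |
| $\mathbb P_{\mathbb P^2}(\mathcal O\oplus\mathcal O(2))$ | $a\le2,\ b+c\le5-2a$ | 194 |
| $\mathbb P_{\mathbb P^1\times\mathbb P^1}(\mathcal O\oplus\mathcal O(1,1))$ | $a\le2,\ b\le3-a,\ c\le3-a$ | 156 |

This proves the lemma. ∎

**Proposition 4.3.** *If $X$ has a rational contraction onto a curve, then $L^4\le620$.*

*Proof.* The curve is $\mathbb P^1$, and the general fiber $F$ of $\pi\colon\widetilde X\to\mathbb P^1$ is a smooth Fano threefold. We filter $H^0(X,mL)=H^0(\widetilde X,-mK_{\widetilde X})$ by the order $j$ along $F$.

Suppose there is an exceptional line $\ell$. It has degree $-1$, so it is not contracted and meets $F$ at a point $x$. The divisor $-mK_{\widetilde X}-jF$ has degree at most $-m-j$ on $\ell$. Since $\ell$ has conormal bundle $\mathcal O(1)^3$, its sections vanish along $\ell$ to order at least $m+j$. By (1) and Lemma 4.2, $L^4\le4J<580$.

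Otherwise $\widetilde X=X$. Choose an extremal ray positive on $F$. The fibers of its contraction map finitely to $\mathbb P^1$, so (C) applies. For a conic bundle, nonzero sections have $j\le2m$, and $L^4\le8V\le512$. For a blow-up with exceptional divisor $E$, sections of $mL-jF$ vanish along $E$ to order at least $j-m$. Applying Lemma 4.1 to a component of $E\cap F$ gives $L^4\le4I\le620$. ∎

## 5. Horizontal curves and combs

**From now on, assume $L^4\ge625$ and $X\not\cong\mathbb P^4$.** Let $\pi$ be given by Corollary 3.5. By Proposition 4.3, $k=\dim Z$ is $2$ or $3$. Exceptional lines cannot dominate $Z$, so $\pi$ restricts to a smooth proper morphism $X^0\to Z^0$ between dense open subsets of $X$ and $Z$.

Call a curve *horizontal* if it meets $X^0$ and is not contracted. The pullback $H$ of an ample divisor is positive on horizontal curves and zero on curves in fibers over $Z^0$. **No standard family on $X$ is horizontal.**

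Consider the components of the space of rational curves whose general member is horizontal and whose locus dominates $Z$. They exist because $X$ is rationally connected. Choose one, $\mathcal H$, of minimal degree $d\ge1$. Let $C$ be its general member, $W$ the closure of its locus, and $c=\operatorname{codim}W$.

A limit cycle of $\mathcal H$ meeting a general fiber has a horizontal component meeting that fiber. By minimality of $d$, the cycle is integral. Thus the subfamily $\mathcal H_x$ through a general point $x\in W$ is proper. All curves in its locus are numerically proportional to $C$ [K96, II.4.21]. Hence this locus meets the fibers over $Z^0$ in finite sets.

Let $\widehat W\to W$ be the functorial resolution. The curve $C$ lifts to a free curve on $\widehat W$. It is standard by bend-and-break, say with $p$ summands $\mathcal O(1)$. In particular $W\ne X$. The locus of $\mathcal H_x$ has dimension $p+1$, and $\dim\mathcal H=\dim W+p-1\ge d+1$. Therefore
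$$p+1\le k,\qquad 1\le c\le4-k,\qquad d+c\le p+2. \tag{7}$$
If $c=1$, the deformation estimate on the local complete intersection $W$ [K96, II.1.3] gives $-K_W\cdot C\le p+2$. By adjunction,
$$-W\cdot C\le p+2-d. \tag{8}$$

**Lemma 5.1.** *Suppose $c=1$. Let $T$ be a free family contracted by $\pi$, with $W\cdot T>0$. There is a horizontal free family $C'$ such that*
$$C'\equiv C+jT,\qquad1\le j\le p+2-d,\qquad r(C')\ge\max\{p+2,\ r(T)+1\}.$$
*Its closure in the space of stable maps contains a comb with general handle $C$ and $j$ general teeth from $T$, together with all nearby combs.*

*Proof.* The evaluation map of a free family is smooth along free members. So a general member of $T$ meets $W$ at a general point. Put $q=p+2-d$, and attach $q$ such teeth at general points of $C$. Locally these combs form a family of dimension
$$(p+2)+q(L\cdot T-1)=d+qL\cdot T.$$
Every component of the space of genus zero stable maps of this class has dimension at least $d+qL\cdot T+1$. So some deformation smooths at least one node.

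Thus a subcomb with $j\ge1$ teeth is a limit of irreducible curves $C'$. They are free, because the teeth pass through general points of $X$. They are horizontal, because $H\cdot C'>0$. There are only finitely many choices of subcomb and of family $C'$. One choice therefore works for all general combs in an irreducible family.

Let $\Omega\subset X\times X$ be the closure of the set of pairs joined by members of $C'$. It is irreducible and dominates both factors. For general $x$, the fiber $\Omega_x$ has pure dimension $r(C')$. No component of $\Omega_x$ lies in $W$, or in the fiber of $\pi$ through $x$.

Place $x$ on a tooth. Fixing that tooth and varying the handle sweeps out a subset of $\Omega_x\cap W$ of dimension $p+1$. Varying the tooth through $x$ sweeps out a subset of $\Omega_x$ of dimension $r(T)$, inside the fiber of $\pi$. Both dimensions are therefore smaller than $r(C')$. ∎

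## 6. The base is not a surface

Suppose $k=2$. The general fiber $F$ is a del Pezzo surface.

If $p=0$, then $c=d=1$ by (7). Some standard family $T$ on $F$ is positive on $W|_F$. Indeed, on $\mathbb P^1\times\mathbb P^1$ use a ruling. On a blow-up of $\mathbb P^2$, use general lines or lines through a blown-up point. Such a curve is also standard on $X$. Lemma 5.1 gives
$$L\cdot C'=r(T)+2\le r(C')+1.$$
So $C'$ is standard and horizontal, a contradiction.

Hence $p=1$, and $(c,d)$ is $(1,1)$, $(1,2)$ or $(2,1)$. The locus of a general $\mathcal H_x$ dominates $Z$, so the members of $\mathcal H$ meeting $F$ dominate $W$.

Let $D\in|mL|$ have multiplicity $t$ along $F$ and $s$ along $W$. We claim
$$t\le md+(3-d)s\quad(c=1),\qquad t\le m+s\quad(c=2). \tag{9}$$

If $c=1$, choose $C$ meeting $F$ and not contained in $D-sW$. Then $t\le(D-sW)\cdot C$, and (8) applies.

If $c=2$, choose a general $C$ through a point of the finite set $W\cap F$, and mark that point. At a general point of $C$, attach a very free curve $T\subset X$ with general tangent direction. Its local intersection number with $D$ at the node is $s$.

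Nearby combs with the marked point in $F$ form a family of dimension $1+1+(L\cdot T-2)=L\cdot T$. The space of all pointed stable maps with marked point in $F$ has local dimension at least $1+L\cdot T$. So the comb smooths to a curve $C'\not\subset D$ whose marked point lies in $F$. The marked point contributes at least $t$ to $D\cdot C'$. The intersections on $T$ away from the node persist and contribute $D\cdot T-s$. Since $D\cdot C'=m+D\cdot T$, this proves (9).

Let $\Gamma$ be a component of $W\cap F$. It is a curve if $c=1$ and a point if $c=2$. The normal bundle of $F$ is trivial, so the leading term of $D$ along $F$ consists of $t+1$ sections of $-mK_F$. They vanish to order at least $s$ along $\Gamma$, because $W$ and $F$ are transverse at its general point.

Let $g(u)$ be the volume of the subseries of $-K_F$ with normalized order along $\Gamma$ at least $(u-d)_+/(3-d)$ if $c=1$, or at least $(u-1)_+$ if $c=2$. Counting leading terms gives
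$$L^4\le12\int_0^\infty u\,g(u)\,du. \tag{10}$$

Contracting a $(-1)$-curve that does not contain $\Gamma$ does not decrease $g$. A del Pezzo surface of Picard number at least three has two disjoint $(-1)$-curves. So in estimating (10) we may assume that $F$ is $\mathbb P^2$, or $\mathbb P^1\times\mathbb P^1$, or $\mathbb F_1$ with $\Gamma$ contained in the negative section. In the first two cases, replacing a curve $\Gamma$ by a line or a suitable ruling does not decrease $g$.

These cases are toric. The right side of (10) is $12\int_P\varphi^2$, with $P\subset\mathbb R^2_{\ge0}$ and $\varphi$ as follows.

| $F$ | $P$ | $\varphi=1+2x$ | $\varphi=2+x$ | $\varphi=1+x+y$ |
|---|---|---|---|---|
| $\mathbb P^2$ | $x+y\le3$ | 594 | 513 | 513 |
| $\mathbb P^1\times\mathbb P^1$ | $x\le2,\ y\le2$ | 496 | 448 | 464 |
| $\mathbb F_1$ | $x\le2,\ y\le1+x$ | 592 | 496 | 560 |

The three columns correspond to $(c,d)=(1,1),(1,2),(2,1)$. Thus $L^4\le594$, a contradiction.

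## 7. The base is a threefold

Now $k=3$ and $c=1$. Let $T$ be the general fiber, a standard curve of degree two. Let $\mathcal V\subset T_X$ be the foliation by fibers. We have $W\cdot T\ge1$.

Apply Lemma 5.1. If $j=1$, then $L\cdot C'=d+2\le p+3\le r(C')+1$, so $C'$ is standard. This is impossible. Hence $j\ge2$, and
$$(p,d)\in\{(2,1),\ (2,2),\ (1,1)\}. \tag{11}$$

If $p=1$, then $j=2$ and $L\cdot C'=5$. Since $C'$ is not standard, $r(C')=3$. Its splitting type is $(2,2,1,0)$ or $(3,1,1,0)$. Moreover, **$C'$ is generating**. Otherwise Lemma 2.1 would give a rational contraction with three-dimensional fibers, contrary to Proposition 4.3.

**Step 1. If $p=1$, then $W\cdot T=1$.**

Suppose $W\cdot T\ge2$. The class $\beta=[C]+[T]$ is nonnegative on $W$ by (8), and on all other prime divisors because $C$ covers $W$. So it is movable, of degree three.

Apply Proposition 3.3 to $\{[T],[C'],\beta\}$. The generating family $C'$ is not tangent to $\mathcal G$. By Lemma 3.4, $T$ is tangent to $\mathcal G$. From (2) and the splitting type,
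$$\deg_{C'}\mathcal F_1\le2,\qquad\deg_{C'}\mathcal F_i\le3\quad(i\le3).$$
A term containing $\mathcal V$ is pulled back from a foliation on $Z$, so it has degree $2$ on $T$. Every other term has degree at most $0$ on $T$, by (2).

We also claim that $\deg_C\mathcal F_1\le1$, if the line bundle $\mathcal F_1$ occurs. If it is generically transverse to $W$, then $T_{\widehat W}|_C\oplus\mathcal F_1|_C$ injects into $T_X|_C$, giving $3+\deg_C\mathcal F_1\le1$. If it is tangent to $W$, its pullback maps nontrivially to $T_{\widehat W}$, since vector fields lift to the functorial resolution [K07, 3.9]. Degree at least $2$ would make $C$ a leaf of this rank one foliation. This is impossible, because $C$ moves with a general point fixed.

Let $\mathcal F_i$ be the smallest term containing $\mathcal V$, so $i\le3$. Inequality (5) for $T$ gives $b_i\le1$. Recall that $\beta=[C']-[T]$.

- If $i=1$, then $\deg_\beta\mathcal F_1\le0$, and the other proper terms have $\beta$-degree at most $1$. So (5) gives $b_2+2b_4\le3$.
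- If $i=2$, then all proper terms have $\beta$-degree at most $1$. So $b_1+2b_4\le3$, and $b_1b_2b_3b_4\le b_1b_4^2\le1$.
- If $i=3$, then (5) for $C'$ gives $2b_1+b_2+2b_4\le5$. Since $b_2\le b_3\le1$, we get $b_1b_2b_3b_4\le b_2(5-b_2)^2/16\le1$.

Each case contradicts Lemma 3.4.

**Step 2. The family $C$ is generating on $\widehat W$, and all curves in $W$ are numerically proportional in $X$.**

If $p=2$, then $C$ is very free on $\widehat W$ and $W$ is the locus of $\mathcal H_x$. Both assertions follow.

Let $p=1$. By Step 1, $W$ is birational to $Z$. If $C$ is not generating on $\widehat W$, some nonconstant rational function $f$ pulled back from $Z$ is constant on general members of $\mathcal H$. It is then constant on the combs of Lemma 5.1, which have two teeth.

Fix a general point $x$ on the first tooth. The handles sweep out a surface that is generically finite over its image in $Z$. So the second teeth sweep out a threefold in $\Omega_x$, on which $f=f(x)$. Since $\Omega$ is irreducible of dimension $4+3$, the equality $f(x)=f(y)$ holds generically on $\Omega$. This contradicts the fact that $C'$ is generating.

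Thus $C$ is generating on $\widehat W$. The quotient of $\widehat W$ by chains of these curves and their limit cycles is therefore a point [K96, IV.4.16]. The images of the limit cycles in $X$ have degree $d=1$, so they are integral. Hence $W$ is chain connected by a proper family of integral rational curves of class $[C]$. The second assertion follows from [K96, IV.3.13.3].

**Step 3. Identification of $X$.**

We have $\rho(X)>1$, since $H\ne0$ and $H\cdot T=0$. Choose an extremal ray positive on $W$. By Step 2 and Lemma 2.2, its contraction is finite on $W$, and is a smooth blow-up or a conic bundle.

Put $\kappa=(4/(p+2))^3$. The pseudoeffective threshold of $W$ with respect to $L$ is at most $2/(W\cdot T)$. We compute $L^4$ by integrating restricted volumes on $W$, and bound these by Corollary 3.2 and (8).

Suppose the contraction is a blow-up, with exceptional divisor $E$. Then $E\ne W$ and $E$ meets $W$, so $E\cdot C\ge1$ by Step 2. Intersecting with a fiber of $E$ shows that sections of $L-sW$ vanish along $E$ to normalized order at least $(s-1)_+$. Therefore
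$$L^4\le4\kappa\int_0^2\big(d+(p+2-d)s-(s-1)_+\big)^3ds.$$
In the three cases of (11), this equals $605$, $489$ and $\frac{64}{27}\cdot215<510$. This is a contradiction.

So the contraction is a conic bundle $X\to Y$, with $Y$ smooth. Its general fiber is standard, hence is contracted by $\pi$, hence is $T$. If $W\cdot T\ge2$, then
$$L^4\le4\kappa\int_0^1\big(d+(p+2-d)s\big)^3ds\le120.$$
Thus $W\cdot T=1$. Since $W$ is relatively ample, every conic is smooth. The finite birational map $W\to Y$ is an isomorphism. So $X$ is a $\mathbb P^1$-bundle with a section.

By Step 2, $\rho(Y)=1$. Since $Y$ is rationally connected, it is Fano. Let $\mathcal O(1)$ be the ample generator of $\operatorname{Pic}Y$, and let $\iota$ be the index. Kodaira vanishing gives $H^1(Y,\mathcal O(a))=0$ for all integers $a$, so the extension defined by the section splits. Therefore
$$X\cong\mathbb P_Y(\mathcal O\oplus\mathcal O(a)),\qquad a\ge0.$$
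This bundle is Fano exactly when $a<\iota$, and its degree is
$$L^4=8(-K_Y)^3\Big(1+\frac{a^2}{\iota^2}\Big).$$

If $\iota\le2$, then $(-K_Y)^3\le40$ by [IP], so $L^4\le400$. If $Y=Q$, then $L^4\le624$, with equality for $a=2$. If $Y=\mathbb P^3$, the values $a=0,1,2,3$ give $512$, $544$, $640$ and $800$.

Since $L^4\ge625$, we conclude that $Y=\mathbb P^3$ and $a\in\{2,3\}$. This proves the Theorem. ∎

## References

- [AW] M. Andreatta, J. Wiśniewski, *A view on contractions of higher dimensional varieties*, Proc. Sympos. Pure Math. 62 (1997).
- [Ba] V. Batyrev, *On the classification of toric Fano 4-folds*, J. Math. Sci. 94 (1999).
- [BJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).
- [BY] P. Bie, Z. Yu, *Sharp anticanonical volume bounds for Gorenstein Fano fourfolds of Picard number one*, arXiv:2610.09419.
- [C12] C. Casagrande, *On the Picard number of divisors in Fano manifolds*, Ann. Sci. Éc. Norm. Supér. 45 (2012).
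- [C13] C. Casagrande, *On the birational geometry of Fano 4-folds*, Math. Ann. 355 (2013).
- [CMS] K. Cho, Y. Miyaoka, N. Shepherd-Barron, *Characterizations of projective space and applications to complex symplectic manifolds*, Adv. Stud. Pure Math. 35 (2002).
- [CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).
- [Cu] S. D. Cutkosky, *Elementary contractions of Gorenstein threefolds*, Math. Ann. 280 (1988).
- [Fu] K. Fujita, *Optimal bounds for the volumes of Kähler–Einstein Fano manifolds*, Amer. J. Math. 140 (2018).
- [GKP] D. Greb, S. Kebekus, T. Peternell, *Movable curves and semistable sheaves*, Int. Math. Res. Not. (2016).
- [Hw] J.-M. Hwang, *On the degrees of Fano 4-folds of Picard number 1*, J. Reine Angew. Math. 556 (2003).
- [IP] V. Iskovskikh, Yu. Prokhorov, *Fano Varieties*, Encyclopaedia Math. Sci. 47, Springer, 1999.
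- [K96] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- [K07] J. Kollár, *Lectures on Resolution of Singularities*, Princeton University Press, 2007.
- [KMM] J. Kollár, Y. Miyaoka, S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).
- [LM] R. Lazarsfeld, M. Mustață, *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
- [LZ] Lyu and Zhang, *Quantized volume comparison for Fano manifolds, II*, arXiv:2608.17397.
- [PCS] V. Przyjalkowski, I. Cheltsov, K. Shramov, *Hyperelliptic and trigonal Fano threefolds*, Izv. Math. 69 (2005).
- [Sa] H. Sato, *Toward the classification of higher-dimensional toric Fano varieties*, Tohoku Math. J. 52 (2000).
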